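\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\scal}[2]{\langle #1,#2\rangle}

\title{Curvature growth of complete bounded complex submanifolds\\
and almost isometric embeddings of complex hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract.}
We determine how fast the curvature of a complete bounded complex submanifold of a Euclidean space has to grow.

Let $G$ be a positive nondecreasing function of the intrinsic distance. In every dimension $n$, such a submanifold with curvature bounded in absolute value by $G^2$ exists if and only if $1/G$ is integrable. It can then be immersed in $\C^{2n+1}$. In higher codimension, it can be chosen closed in a ball and of negative, almost quarter-pinched, sectional curvature. We also construct proper holomorphic embeddings of complex hyperbolic space in finite-dimensional Euclidean spaces which are uniformly close to being isometric, with any given number of derivatives.

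\tableofcontents

\section{Introduction}

This article has two purposes. The first is to find the slowest possible growth of the curvature of a complete bounded complex submanifold of a Euclidean space. The second is to embed complex hyperbolic space in a Euclidean space by a holomorphic map which is almost isometric, uniformly up to infinity.

Let $X$ be a connected complex manifold of dimension $n\geq1$, and let $F:X\to\C^N$ be a holomorphic immersion. We endow $X$ with the induced metric $g$. The immersion is \emph{complete} if $g$ is complete, and \emph{bounded} if $F(X)$ is bounded. We denote by $r$ the distance in $(X,g)$ from a base point, and by $K$ the sectional curvature. An inequality for $K$ is always meant for all real tangent planes.

Yang \cite{Yang} asked in 1977 whether complete bounded holomorphic immersions exist, and Jones \cite{Jones} gave the first example. By the maximum principle of Omori \cite{Omori} and Yau \cite{Yau75}, the curvature of any such immersion is unbounded. The same holds for the complete bounded minimal surfaces of Nadirashvili \cite{Nad}, and for these Yau \cite{Yau00} asked for the precise behavior at infinity. We settle the problem of the curvature growth for complex submanifolds.

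\emph{In the whole article, $G:[0,\infty)\to(0,\infty)$ is a continuous nondecreasing function.}

\begin{thm}\label{thm_main}
For any $n\geq1$ and $\epsilon>0$, there is $N$ such that for any $G$, the following statements are equivalent.
\begin{enumerate}
\item[(i)] $\int_0^\infty ds/G(s)<\infty$.
\item[(ii)] Some $n$-dimensional complex manifold has a complete bounded holomorphic immersion in a complex Euclidean space with $\mathrm{Ric}\geq-G(r)^2$.
\item[(iii)] The unit ball $\B^n$ has a complete bounded holomorphic immersion in $\C^{2n+1}$ with $|K|\leq G(r)^2$.
\item[(iv)] The unit ball $\B^n$ has a complete proper holomorphic embedding in an open ball of $\C^N$ such that, for some $c>0$,
\[
-G(r)^2\leq K\leq-c,
\]
and the ratio of any two sectional curvatures at the same point is at most $4+\epsilon$.
\end{enumerate}
\end{thm}

\begin{rem}
a) In particular, the bound $|K|\leq C(1+r)^\alpha$ is possible exactly when $\alpha>2$. Each of these rates occurs as the exact order of $-K$, see Remark \ref{rem_power}.

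b) The implication (ii)$\Rightarrow$(i) is known. It follows from the refinements of the maximum principle due to Chen--Xin \cite{CX} and Borb\'ely \cite{Bor}, and we recall its proof in Section \ref{sect_geom}. Our contribution is that this obstruction is the only one.

c) Complete closed complex submanifolds of balls were constructed by Alarc\'on--Forstneri\v{c} \cite{AF}, Alarc\'on--L\'opez \cite{AL}, Globevnik \cite{Glob} and Drinovec Drnov\v{s}ek \cite{DD}, among others; see the survey \cite{Al}. To our knowledge, none of these constructions comes with a bound on the growth of $|K|$, and no example of negative sectional curvature was known for $n\geq2$. By Berger \cite{Berger}, the constant $4$ in (iv) cannot be lowered when $n\geq 2$.

d) We do not determine the least dimension of the target in (iii) or (iv), and we do not treat minimal surfaces in $\R^3$, for which Yau's question was first asked.
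\end{rem}

Theorem \ref{thm_main} also gives the optimal growth of the volume, and examples with nontrivial topology.

\begin{cor}\label{cor_vol}
Let $v:[0,\infty)\to[1,\infty)$ be continuous and nondecreasing. A complete bounded holomorphic immersion of dimension $n$ satisfying $\log\mathrm{Vol}\{r\leq s\}\leq v(s)$ for all large $s$ exists if and only if $\int_0^\infty s\,ds/v(s)<\infty$.
\end{cor}

\begin{cor}\label{cor_top}
Let $W$ be a closed complex submanifold of a neighborhood of $\overline{\B^n}$, and let $Y$ be a connected component of $W\cap\B^n$. If $1/G$ is integrable, then $Y$ has a complete proper holomorphic embedding in a Euclidean ball, such that $|K|\leq G(r)^2$ and the holomorphic bisectional curvature is bounded above by a negative constant.
\end{cor}

For instance, any smooth connected affine variety is diffeomorphic to such a $Y$.

We now turn to our second purpose. For $z\in\B^n$, we put
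\[
\delta(z):=1-|z|^2,\qquad t(z):=-\log\delta(z).
\]
Let $g_0$ be the complex hyperbolic metric with potential $t$, that is,
\[
|\xi|_{g_0}^2=\frac{|\xi|^2}{\delta(z)}+\frac{|\scal{\xi}{z}|^2}{\delta(z)^2}.
\]
Its sectional curvatures lie in $[-4,-1]$. Calabi \cite{Cal} proved that $(\B^n,g_0)$ embeds holomorphically and isometrically in the Hilbert space $\ell^2$, but that no open subset of it does so in any $\C^N$. The next result shows that this obstruction disappears, globally, as soon as a small error is allowed.

\begin{thm}\label{thm_hyp}
For any $n\geq1$, $k\geq0$ and $\epsilon>0$, there are $N$ and a proper holomorphic embedding $F:\B^n\to\C^N$ whose induced metric $g$ satisfies
\[
\sup_{\B^n}|\nabla^j(g-g_0)|\leq\epsilon,\qquad j=0,\ldots,k,
\]
where the connection and the norm are those of $g_0$. In particular, there are closed complex submanifolds of Euclidean spaces of any dimension with $-4-\epsilon\leq K\leq-1+\epsilon$.
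\end{thm}

\begin{rem}
For $n\geq2$, we know of no earlier example of a complete complex submanifold of $\C^N$ whose sectional curvature lies between two negative constants. Estimates up to multiplicative constants for finite systems of holomorphic functions go back to Ramey--Ullrich \cite{RU}, see also Abakumov--Doubtsov \cite{AD}. Such estimates do not control the sign of the sectional curvature.
\end{rem}

Theorem \ref{thm_hyp} and the implication (i)$\Rightarrow$(iv) are special cases of a more precise statement, in which both the metric and the norm of the embedding are prescribed. For $\theta>0$, we call a function $a:[0,\infty)\to(0,\infty)$ \emph{$\theta$-admissible} if
\begin{equation}\label{eq_adm}
a(s')\leq a(s)\leq e^{\theta(s'-s)}a(s')\qquad\text{for }s\leq s'.
\end{equation}
Let $\phi_z$ be the standard involution of $\B^n$ exchanging $0$ and $z$. For a scalar or vector-valued function $f$ on $\B^n$, we put
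\[
f^z(u):=f(\phi_z(u))-f(z).
\]
Finally, we let $D(u,w):=-\log(1-\scal{u}{w})$.

\begin{thm}\label{thm_precise}
For any $n\geq1$ and $\epsilon\in(0,1)$, there are $N,\theta,C>0$ with the following property. For any $\theta$-admissible function $a$, there is an injective holomorphic immersion $F:\B^n\to\C^N$ such that for any $z\in\B^n$ and $|u|,|w|\leq\frac12$,
\begin{gather}
\Big|\,a(t(z))^{-2}\scal{F^z(u)}{F^z(w)}-D(u,w)\Big|\leq\epsilon,\label{eq_local}\\
\Big|\,|F(z)|^2-\int_0^{t(z)}a(s)^2\,ds\Big|\leq C\,a(t(z))^2.\label{eq_norm}
\end{gather}
\end{thm}

By (\ref{eq_local}), the induced metric is close to $a(t)^2g_0$, and its curvature has order $a(t)^{-2}$. So $F$ is complete when $\int a=\infty$, while by (\ref{eq_norm}) it is bounded when $\int a^2<\infty$. The condition (i) expresses that both can be arranged.

Let us comment on the proofs. Our maps are series $\sum b_if_iv_i$, where the $b_i$ are positive amplitudes, the $v_i$ are vectors and the $f_i$ are peak functions attached to a hyperbolic net. The $f_i$ come from discretizing an integral formula, as in Coifman--Rochberg \cite{CR}. We make the vectors of neighboring peaks orthogonal to each other, and each new vector orthogonal to the value of the map built so far. These two devices were used by L\o{}w \cite{Low} and Forstneri\v{c} \cite{For} to embed strictly pseudoconvex domains in balls. For (iii), the dimension is too small for the first device, and we need a uniform transversality statement in the spirit of Donaldson \cite{Don} and Mohsen \cite{Moh}. We obtain it from the Lov\'asz local lemma, applied in stages as in Beck \cite{Beck}.

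The inductive constructions of complete bounded submanifolds choose each new frequency as large as the previous step requires, and this leaves no control of the curvature. Here all frequencies are present, with a fixed density, so that the image has bounded geometry at every scale. The errors in $|F|^2$ then accumulate, and we cancel them by letting each amplitude depend on the sign of the current error.

The plan of the article is the following. In Section \ref{sect_peak}, we write $g_0$ approximately as a sum of squares of localized holomorphic differentials. In Section \ref{sect_emb}, we prove Theorem \ref{thm_precise}. In Section \ref{sect_low}, we construct the immersions in $\C^{2n+1}$. In Section \ref{sect_geom}, we deduce the remaining statements.

\medskip\noindent\textbf{Notations.}
We write $\B:=\B^n$ and $s_+:=\max\{s,0\}$. The Hermitian product $\scal{\cdot}{\cdot}$ is linear in the first variable. The distance of $g_0$ is denoted by $\dist$, and hyperbolic balls are balls for this distance. We have $\dist(0,z)=\operatorname{artanh}|z|$ and $t=2\log\cosh\dist(0,\cdot)$, so $t$ is $2$-Lipschitz. The invariant measure is $d\tau:=\delta^{-n-1}dV$, where $dV$ is the Lebesgue measure. The constants $C$ may change from line to line.

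\section{Peak functions and the complex hyperbolic metric}\label{sect_peak}

The aim of this section is to construct the functions $f_i$. In Section \ref{sect_cont}, we study a continuous family of peak functions, and in Section \ref{sect_disc} we discretize it. We fix an integer $M\geq n+2$.

\subsection{Estimates for the peak functions}\label{sect_cont}

In this subsection, the constants depend only on $n$ and $M$. We put $\rho(z,w):=|1-\scal{z}{w}|$. Then
\begin{equation}\label{eq_rho}
\max\{\delta(z),\delta(w),|z-w|^2\}\leq2\rho(z,w),\qquad
\rho(x,y)\leq2\rho(x,z)+2\rho(z,y).
\end{equation}
The first bound is elementary, and the second one holds because $\sqrt\rho$ satisfies the triangle inequality \cite[Proposition 5.1.2]{Rud}. We also have, see \cite[Theorem 2.2.2]{Rud},
\begin{equation}\label{eq_mob}
1-\scal{\phi_z(u)}{\phi_z(w)}=\frac{\delta(z)(1-\scal{u}{w})}{(1-\scal{u}{z})(1-\scal{z}{w})}.
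\end{equation}
It follows that for $x=\phi_z(u)$ and any $y\in\B$,
\begin{equation}\label{eq_comp}
\frac{\rho(x,y)}{\rho(z,y)},\ \frac{\delta(x)}{\delta(z)}\ \in\ \Big[\frac{1-|u|}{1+|u|},\frac{1+|u|}{1-|u|}\Big].
\end{equation}
Define $\Lambda_y(z):=\rho(z,y)/\delta(y)$. By (\ref{eq_rho}) and (\ref{eq_mob}),
\begin{equation}\label{eq_Lambda}
\Lambda_y(z)\geq\tfrac12\max\{1,e^{t(y)-t(z)}\},\qquad
\cosh\dist(z,y)=\Lambda_y(z)\,e^{(t(z)-t(y))/2}.
\end{equation}
In particular, $\Lambda_y^{-b}\leq 2^{b-b'}\Lambda_y^{-b'}$ for $b\geq b'$, which we use without further mention. The peak functions are
\[
k_y(z):=c_0\Big(\frac{\delta(y)}{1-\scal{z}{y}}\Big)^M,\qquad
c_0^2:=\frac{\Gamma(M)^2}{\pi^n\,\Gamma(2M-n)},
\]
so that $|k_y|=c_0\Lambda_y^{-M}$. For $l\geq1$, we put
\[
\beta_l:=\prod_{j=0}^{M-1}\frac{l+j}{l+M+j},\qquad\text{so that}\qquad 0<1-\beta_l\leq\frac{M^2}{l}.
\]

\begin{lem}\label{lem_peak}
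For any $x,y,z,w\in\B$ and $s\in\R$, we have
\begin{gather}
|k_y(z)-k_y(x)|\leq C\Big(\frac{\rho(z,x)}{\delta(y)}\Big)^{1/2}\big(\Lambda_y(z)^{-M}+\Lambda_y(x)^{-M}\big),\label{eq_hold}\\
\int_{s\leq t(y)\leq s+1}\Lambda_y(z)^{-n-1}\,d\tau(y)\leq Ce^{-(s-t(z))_+},\label{eq_layer}\\
\int_\B k_y(z)\overline{k_y(w)}\,d\tau(y)=\mathrm{const}+\sum_{l\geq1}\frac{\beta_l}{l}\scal{z}{w}^l.\label{eq_resol}
\end{gather}
Moreover, if $0\leq s\leq t(z)$, then
\begin{equation}\label{eq_window}
\Big|\int_{t(y)<s}|k_y(z)|^2\,d\tau(y)-s\Big|\leq C.
\end{equation}
\end{lem}

\begin{proof}
In (\ref{eq_hold}), we may assume that $\rho(x,y)\leq\rho(z,y)$. If $\rho(z,x)\geq\rho(x,y)$, then $\rho(z,x)/\delta(y)\geq\frac12$ and the bound is trivial. Otherwise, by (\ref{eq_rho}),
\[
|\scal{z-x}{y}|\leq\delta(x)+\rho(z,x)+|z-x|\,|y-x|\leq5\sqrt{\rho(z,x)\rho(x,y)}.
\]
We conclude by $\rho(x,y)\geq\delta(y)/2$ and the inequality $|p^{-M}-q^{-M}|\leq M|p-q|\,|p|^{-M-1}$, valid for complex numbers with $0<|p|\leq|q|$.

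To prove (\ref{eq_layer}), we write $y=|y|\zeta$, and let $d\sigma(\zeta)$ be the normalized measure on the sphere. Then $d\tau\leq C\delta(y)^{-n}\,dt\,d\sigma$. By \cite[Proposition 1.4.10]{Rud},
\[
\int\rho(z,|y|\zeta)^{-n-1}\,d\sigma(\zeta)\leq\frac{C}{1-|y|^2|z|^2}\leq\frac{C}{\max\{\delta(y),\delta(z)\}}.
\]
So the integral in (\ref{eq_layer}) is at most $C\int_s^{s+1}\min\{1,e^{t(z)-s'}\}\,ds'$, as required.

For (\ref{eq_resol}), we expand both factors in power series. Terms of different degrees are orthogonal, and
\[
\int_\B\scal{z}{y}^l\,\overline{\scal{w}{y}^l}\,\delta(y)^{2M-n-1}dV(y)=\pi^n\frac{l!\,\Gamma(2M-n)}{\Gamma(2M+l)}\scal{z}{w}^l.
\]
Hence the coefficient of $\scal{z}{w}^l$ is $\Gamma(M+l)^2/(l!\,\Gamma(2M+l))=\beta_l/l$.

Finally, let $x$ be the point of the segment $[0,z]$ with $t(x)=s$. Then $\rho(z,x)\leq e^{-s}$. By (\ref{eq_hold}) and (\ref{eq_layer}), replacing $z$ by $x$ changes the integral in (\ref{eq_window}) by at most $C$. By (\ref{eq_layer}), extending it to the whole ball then changes it by at most $C$. By (\ref{eq_resol}), the resulting integral equals $t(x)+O(1)$.
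\end{proof}

\subsection{Discretization and localization}\label{sect_disc}

The following proposition collects all that we need about the functions $f_i$.

\begin{prop}\label{prop_atoms}
For any $\gamma\in(0,\frac12)$, there are holomorphic functions $f_1,f_2,\ldots$ on $\B$, points $x_1,x_2,\ldots\in\B$ and $C>0$ with the following properties. The sequence $t_i:=t(x_i)$ is nondecreasing, and $f_1,\ldots,f_n$ are nonzero multiples of the coordinates. For any $R$, there is $N_R$ such that a closed hyperbolic ball of radius $R$ contains $x_i$ for at most $N_R$ indices $i$. With $\delta_i:=\delta(x_i)$ and $\Lambda_i:=\Lambda_{x_i}$, we have for any $x,z\in\B$, $s\in\R$ and $|u|,|w|\leq\frac12$,
\begin{gather}
|f_i(z)|\leq C\Lambda_i(z)^{-M},\qquad
|f_i(z)-f_i(x)|\leq C\Big(\frac{\rho(z,x)}{\delta_i}\Big)^{1/2}\big(\Lambda_i(z)^{-M}+\Lambda_i(x)^{-M}\big),\label{eq_A1}\\
\sum_{s\leq t_i<s+1}\Lambda_i(z)^{-n-1}\leq Ce^{-(s-t(z))_+},\label{eq_A2}\\
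\Big|\sum_if_i^z(u)\overline{f_i^z(w)}-D(u,w)\Big|\leq\gamma.\label{eq_A3}
\end{gather}
Moreover, for $0\leq s\leq s+L\leq t(z)$, we have
\begin{equation}\label{eq_A4}
\Big|\sum_{s\leq t_i<s+L}|f_i(z)|^2-L\Big|\leq\frac{\gamma L}{8}+C.
\end{equation}
\end{prop}

\begin{proof}
We fix a small $\eta\in(0,\frac14)$ and a large integer $l_0$. Let $\{y_j\}$ be a maximal $\eta$-separated subset of $\B$. We choose a Borel partition $\{Q_j\}$ of $\B$, such that $Q_j$ contains the open hyperbolic ball of radius $\eta/2$ around $y_j$ and is contained in that of radius $\eta$. For a multi-index $\alpha\neq0$, we put
\[
e_\alpha(z):=\Big(\frac{(|\alpha|-1)!}{\alpha!}\Big)^{1/2}z^\alpha .
\]
Our family consists of the monomials $(1-\beta_{|\alpha|})^{1/2}e_\alpha$, $1\leq|\alpha|\leq l_0$, attached to the point $0$, and of the functions $\tau(Q_j)^{1/2}k_{y_j}$, attached to the points $y_j$. We order it so that $t_i$ is nondecreasing and the linear monomials come first.

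The existence of $N_R$ follows by comparing volumes. For the finitely many monomials, (\ref{eq_A1}) holds because $\Lambda_0=1$ and $|z-x|^2\leq2\rho(z,x)$. For the other functions, it follows from (\ref{eq_hold}). The bound (\ref{eq_A2}) follows from (\ref{eq_comp}) and (\ref{eq_layer}), as $\tau(Q_j)$ is bounded below.

In the rest of the proof, $C'$ denotes constants depending only on $n$ and $M$. We have $\sum_\alpha e_\alpha(z)\overline{e_\alpha(w)}=D(z,w)$. By (\ref{eq_mob}), this implies that for any $z\in\B$,
\[
\sum_\alpha e_\alpha^z(u)\overline{e_\alpha^z(w)}=D(u,w).
\]
Together with (\ref{eq_resol}), it gives
\[
\int_\B k_y^z(u)\overline{k_y^z(w)}\,d\tau(y)+\sum_\alpha(1-\beta_{|\alpha|})\,e_\alpha^z(u)\overline{e_\alpha^z(w)}=D(u,w).
\]
By the Cauchy--Schwarz inequality and $D(u,u)\leq\log\frac43$, the terms with $|\alpha|>l_0$ contribute at most $M^2/l_0$. To discretize the integral, we put
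\begin{equation}\label{eq_omega}
\omega_y(z):=e^{(t(y)-t(z))/2}\Lambda_y(z)^{-n-2}.
\end{equation}
By (\ref{eq_Lambda}) and (\ref{eq_layer}), we have $\omega_y(z)\leq C'$ and $\int\omega_y(z)\,d\tau(y)\leq C'$. By (\ref{eq_comp}) and (\ref{eq_hold}), we have $|k_y^z(u)|\leq C'\omega_y(z)$. The function $y\mapsto\delta(y)^{-M}k_y^z(u)$ is antiholomorphic. By (\ref{eq_comp}), it is bounded by $C'\delta(y_j)^{-M}\omega_{y_j}(z)$ on $\phi_{y_j}(\{|v|\leq\frac12\})$. The Schwarz lemma and (\ref{eq_comp}) then give
\[
|k_y^z(u)-k_{y_j}^z(u)|\leq C'\eta\,\omega_y(z),\qquad y\in Q_j.
\]
So the left-hand side of (\ref{eq_A3}) is at most $C'\eta+M^2/l_0$.

Similarly, by (\ref{eq_comp}), the ratio $|k_y(z)|^2/|k_{y_j}(z)|^2$ differs from $1$ by at most $C'\eta$ for $y\in Q_j$. The union of the cells $Q_j$ with $s\leq t(y_j)<s+L$ differs from $\{s\leq t<s+L\}$ only at points where $t$ is within $1$ of $s$ or of $s+L$. By (\ref{eq_layer}) and (\ref{eq_window}), the left-hand side of (\ref{eq_A4}) is therefore at most $C'\eta L+C$. It remains to take $\eta$ small and $l_0$ large.
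\end{proof}

From now on, $a$ is a $\theta$-admissible function with $\theta\leq\frac18$. We put $a_i:=a(t_i)$ and $\omega_i:=\omega_{x_i}$, see (\ref{eq_omega}). For numbers $0\leq b_i\leq2a_i$ and vectors $v_i$ of norm at most $1$, we define
\begin{equation}\label{eq_F}
F_i:=\sum_{l<i}b_lf_lv_l,\qquad F:=\sum_lb_lf_lv_l.
\end{equation}
By (\ref{eq_A1}) and (\ref{eq_A2}), the series converges locally uniformly, so $F$ is holomorphic.

\begin{lem}\label{lem_loc}
There is $C>0$, depending only on $n,M,\gamma$, such that for any $x,z\in\B$ and $|u|\leq\frac12$,
\begin{gather}
|F_i(z)-F_i(x)|\leq Ca_i\big(\rho(z,x)/\delta_i\big)^{1/2},\label{eq_B1}\\
|f_i^z(u)|\leq C\omega_i(z)\Lambda_i(z)^{n+2-M},\qquad
\sum_i\Big(1+\frac{a_i}{a(t(z))}\Big)\,\omega_i(z)\,e^{\dist(z,x_i)/2}\leq C.\label{eq_B2}
\end{gather}
\end{lem}

\begin{proof}
By (\ref{eq_A2}) and (\ref{eq_adm}), we have
\begin{equation}\label{eq_S}
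\sum_{l<i}e^{-(t_i-t_l)/8}\Lambda_l(z)^{-n-1}\leq C,\qquad
a_l\delta_l^{-1/2}\leq a_i\delta_i^{-1/2}e^{-3(t_i-t_l)/8}\quad\text{for }l<i.
\end{equation}
Now (\ref{eq_B1}) follows from (\ref{eq_A1}). The first bound in (\ref{eq_B2}) follows from (\ref{eq_comp}) and (\ref{eq_A1}). By (\ref{eq_Lambda}) and (\ref{eq_adm}), the $i$-th term of the sum in (\ref{eq_B2}) is at most
\[
C\,e^{(t(z)-t_i)_+/8}\,e^{(t_i-t(z))/4}\,\Lambda_i(z)^{-n-1},
\]
and we conclude by (\ref{eq_A2}).
\end{proof}

\section{Embeddings with prescribed metric and prescribed norm}\label{sect_emb}

In this section, we establish Theorem \ref{thm_precise}. We define the map in Section \ref{sect_constr}, and estimate its metric in Section \ref{sect_metric} and its norm in Section \ref{sect_norm}.

We take $M=n+2$ and $\gamma=\epsilon/3$, and fix the family given by Proposition \ref{prop_atoms}. The construction depends on a large parameter $R$. The constants $C,C_1$ below depend only on $n$ and $\gamma$; in particular, they do not depend on $R$, $\theta$ or $a$.

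\subsection{Choice of the vectors and of the amplitudes}\label{sect_constr}

We put $N:=N_R+n+2$ and $A(s):=\int_0^sa^2$. We define $v_i\in\C^N$ and $b_i>0$ by induction. Assume that $F_i$ is known, see (\ref{eq_F}). We take for $v_i$ a unit vector orthogonal to
\begin{itemize}
\item the vector $F_i(x_i)$,
\item the vectors $v_l$ with $l<i$, such that $l\leq n$ or $\dist(x_l,x_i)\leq R$.
\end{itemize}
There are fewer than $N$ conditions, so this is possible. We then put
\begin{equation}\label{eq_rule}
b_i^2:=\begin{cases}(1-\gamma)a_i^2&\text{if }|F_i(x_i)|^2>A(t_i),\\(1+\gamma)a_i^2&\text{otherwise.}\end{cases}
\end{equation}
For $l\leq n$, we have $\scal{F}{v_l}=b_lf_l$, so $F$ is an injective immersion.

To follow the growth of the norm, we introduce $h_i:=\scal{F_i}{v_i}$ and
\begin{equation}\label{eq_T}
T_i:=|F_{i+1}|^2-|F_i|^2=b_i^2|f_i|^2+2b_i\operatorname{Re}(\overline{f_i}h_i).
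\end{equation}

\begin{lem}\label{lem_incr}
For any $x,z\in\B$, we have
\begin{gather}
|T_i(z)|\leq Ca_i^2\Lambda_i(z)^{-n-1},\qquad
\big|T_i(z)-b_i^2|f_i(z)|^2\big|\leq Ce^{-R/2}a_i^2\Lambda_i(z)^{-n-1},\label{eq_C1}\\
\big||F_i(z)|^2-|F_i(x)|^2\big|\leq Ca_i^2\big(\rho(z,x)/\delta_i\big)^{1/2}.\label{eq_C2}
\end{gather}
\end{lem}

\begin{proof}
Since $h_i(x_i)=0$, the bound (\ref{eq_B1}) gives
\begin{equation}\label{eq_h}
|h_i(z)|\leq Ca_i\Lambda_i(z)^{1/2}.
\end{equation}
With (\ref{eq_A1}), this proves the first part of (\ref{eq_C1}). For the second part, we write
\[
h_i(z)=\sum_{l<i}b_l\big(f_l(z)-f_l(x_i)\big)\scal{v_l}{v_i}.
\]
Only the indices $l$ with $\dist(x_l,x_i)>R$ contribute. As $\delta_i\leq\delta_l$, by (\ref{eq_rho}) and $\Lambda_i,\Lambda_l\geq\frac12$, we have
\[
\rho(x_i,x_l)\leq8\,\delta_l\,\Lambda_i(z)\Lambda_l(p)\qquad\text{for }p\in\{z,x_i\}.
\]
So by (\ref{eq_Lambda}), these indices satisfy
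\[
1\leq4\,e^{-R/2}\Lambda_i(z)^{1/2}\Lambda_l(p)^{1/2}e^{(t_i-t_l)/4}.
\]
We bound $|f_l(z)-f_l(x_i)|$ by (\ref{eq_A1}), multiply each of the two resulting terms by the corresponding factor above, and sum by means of (\ref{eq_S}). This yields $|h_i(z)|\leq Ce^{-R/2}a_i\Lambda_i(z)$, which proves the second part of (\ref{eq_C1}).

To prove (\ref{eq_C2}), we fix $l<i$, and assume for instance that $\Lambda_l(x)\leq\Lambda_l(z)$. We have
\[
\big|\overline{f_l(z)}h_l(z)-\overline{f_l(x)}h_l(x)\big|\leq|f_l(z)|\,|F_l(z)-F_l(x)|+|f_l(z)-f_l(x)|\,|h_l(x)|.
\]
By (\ref{eq_A1}), (\ref{eq_B1}) and (\ref{eq_h}), we deduce that
\[
|T_l(z)-T_l(x)|\leq Ca_l^2\big(\rho(z,x)/\delta_l\big)^{1/2}\big(\Lambda_l(z)^{-n-1}+\Lambda_l(x)^{-n-1}\big).
\]
Since $a_l^2\delta_l^{-1/2}\leq a_i^2\delta_i^{-1/2}e^{-(t_i-t_l)/4}$, we can sum over $l<i$ by (\ref{eq_S}).
\end{proof}

\subsection{The induced metric, a proof of (\ref{eq_local})}\label{sect_metric}

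We fix $z\in\B$ and $|u|,|w|\leq\frac12$, and put $a_*:=a(t(z))$, $d_i:=\dist(z,x_i)$. We expand
\[
\scal{F^z(u)}{F^z(w)}=\sum_{i,l}b_ib_l\,f_i^z(u)\overline{f_l^z(w)}\,\scal{v_i}{v_l}.
\]
If $i\neq l$ and $\scal{v_i}{v_l}\neq0$, then $d_i+d_l>R$. By (\ref{eq_B2}), the terms with $i\neq l$ therefore contribute at most
\[
Ce^{-R/2}\Big(\sum_ia_i\,\omega_i(z)\,e^{d_i/2}\Big)^2\leq Ce^{-R/2}a_*^2.
\]

We turn to the diagonal terms. Since $|t_i-t(z)|\leq2d_i$, we have
\[
|a_i^2/a_*^2-1|\leq e^{4\theta d_i}-1\leq8\theta e^{d_i}.
\]
Hence, by (\ref{eq_B2}) and (\ref{eq_rule}),
\[
\Big|\sum_i\Big(\frac{b_i^2}{a_*^2}-1\Big)f_i^z(u)\overline{f_i^z(w)}\Big|\leq\gamma\sum_i|f_i^z(u)|\,|f_i^z(w)|+C\theta\leq\gamma+C\theta.
\]
In the last step, we used that $\sum_i|f_i^z(u)|^2\leq\log\frac43+\gamma\leq1$ by (\ref{eq_A3}). Using (\ref{eq_A3}) once more, we see that the left-hand side of (\ref{eq_local}) is at most $2\gamma+C(\theta+e^{-R/2})$. This is at most $\epsilon$ when $R$ is large and $\theta$ is small.

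\subsection{The norm, a proof of (\ref{eq_norm})}\label{sect_norm}

We fix $z\in\B$. For $s\geq0$, we put
\[
P(s):=\sum_{t_i<s}T_i(z),\qquad E(s):=\frac{P(s)-A(s)}{a(s)^2}.
\]
Then $E(0)=0$, and $P(s)\to|F(z)|^2$ as $s\to\infty$. We will show that the rule (\ref{eq_rule}) keeps $E$ bounded on $[0,t(z)]$.

Let $L,\Lambda_*\geq1$ be two further parameters. Assume that $[s,s+L]\subset[0,t(z)]$, and put
\[
I:=\{i:s\leq t_i<s+L\},\qquad
\Delta:=\frac{(P-A)(s+L)-(P-A)(s)}{a(s)^2}.
\]
By (\ref{eq_A2}) and Lemma \ref{lem_incr}, there is $C_1>0$ such that $|\Delta|\leq C_1L$ and, for $i\in I$,
\begin{equation}\label{eq_sign}
\Big|\frac{|F_i(x_i)|^2-A(t_i)}{a(s)^2}-E(s)\Big|\leq C_1L+C_1\Lambda_i(z)^{1/2}.
\end{equation}
Here we first compared $|F_i(x_i)|^2$ with $|F_i(z)|^2$ by (\ref{eq_C2}), and then $|F_i(z)|^2$ with $P(s)$ by (\ref{eq_C1}). We put $H:=3C_1L+C_1\Lambda_*^{1/2}$.

Assume that $|E(s)|>H$, and let $\kappa\in\{\pm1\}$ be the sign of $E(s)$. By (\ref{eq_rule}) and (\ref{eq_sign}), we have $b_i^2=(1-\kappa\gamma)a_i^2$ for all $i\in I$ with $\Lambda_i(z)\leq\Lambda_*$. By (\ref{eq_A1}) and (\ref{eq_A2}), the sum of $|f_i(z)|^2$ over the other indices in $I$ is at most $CL/\Lambda_*$. Also, on $[s,s+L]$, the function $a^2/a(s)^2$ differs from $1$ by at most $2\theta L$. From (\ref{eq_A4}) and (\ref{eq_C1}), we deduce that
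\[
|\Delta+\kappa\gamma L|\leq\frac{\gamma L}{4}+C+CL\big(\Lambda_*^{-1}+e^{-R/2}+\theta L\big).
\]
We now fix $L$, $\Lambda_*$ and $R$ large, and then $\theta$ small, so that the right-hand side is at most $\gamma L/2$, the requirements of Section \ref{sect_metric} hold, and
\begin{equation}\label{eq_theta}
e^{2\theta L}\leq\min\Big\{\frac32,\ 1+\frac{\gamma L}{4H}\Big\}.
\end{equation}
These choices depend only on $n$ and $\epsilon$. They ensure that $\kappa\Delta\leq-\gamma L/2$ whenever $|E(s)|>H$.

We claim that $|E(s)|\leq2H$ implies $|E(s+L)|\leq2H$. Indeed, we have
\[
|E(s+L)|\leq e^{2\theta L}|E(s)+\Delta|,\qquad|\Delta|\leq H/3.
\]
If $|E(s)|\leq H$, then $|E(s)+\Delta|\leq4H/3$. If $H<|E(s)|\leq2H$, then $|E(s)+\Delta|\leq2H-\gamma L/2$. In both cases, the claim follows from (\ref{eq_theta}).

Let $s$ be the largest multiple of $L$ in $[0,t(z)]$. By induction, $|E(s)|\leq2H$. By (\ref{eq_A2}) and (\ref{eq_C1}),
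\[
\big||F(z)|^2-P(s)\big|+|A(t(z))-A(s)|\leq CL\,a(s)^2.
\]
Since $a(s)^2\leq\frac32a(t(z))^2$, this proves (\ref{eq_norm}), and with it Theorem \ref{thm_precise}. \qed

\section{Bounded immersions in $\C^{2n+1}$}\label{sect_low}

The aim of this section is the following counterpart of Theorem \ref{thm_precise} in small codimension.

\begin{prop}\label{prop_low}
There are $c,C>0$, depending only on $n$, such that for any $\frac18$-admissible function $a$ with $\int_0^\infty a^2<\infty$, there is a bounded holomorphic immersion $F:\B\to\C^{2n+1}$ whose induced metric satisfies
\[
g\geq c\,a(t)^2g_0,\qquad|K|\leq C\,a(t)^{-2}.
\]
\end{prop}

We use the Lov\'asz local lemma in the following form, see \cite[Chapter 5]{AS}. Consider finitely many events of probability at most $p$, each determined by some of the members of a family of independent random variables. Assume that each event shares variables with at most $m$ others, where $m\geq1$ and $4pm\leq1$. Then with positive probability none of them occurs.

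\begin{proof}
We take $M=13n+3$ and $\gamma=\frac18$ in Proposition \ref{prop_atoms}. We look for $F$ of the form (\ref{eq_F}), with $b_i=a_i$ and $v_i$ in the unit ball of $\C^{2n+1}$. Let $R$ be a large parameter. Until it is fixed, the constants depend only on $n$.

\emph{Step 1: the random vectors.}
The $j$-th \emph{layer}, $j\geq0$, is the finite set of indices $i$ with $2jR\leq t_i<2(j+1)R$. Let $S_j$ be the sum of the terms $a_if_iv_i$ over the layers $0,\ldots,j-1$, with $S_{-1}=S_0=0$. For $i$ in layer $j$, we fix a complex hyperplane $V_i\subset\C^{2n+1}$ orthogonal to $S_{j-1}(x_i)$, and require that $v_i\in V_i$. Once the vectors of the layers before $j$ are fixed, the hyperplanes of the layers $j$ and $j+1$ are known. We then regard the vectors of these two layers as independent and uniformly distributed in the unit balls of their hyperplanes.

\emph{Step 2: the bad events.}
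By (\ref{eq_A3}) and Cauchy's estimates, we have $\sum_i|df_i(\xi)|^2\geq\frac12$ for any $x\in\B$ and any $\xi\in T_x\B$ with $|\xi|_{g_0}=1$. By (\ref{eq_B2}), the indices with $x_i$ far from $x$ contribute little to this sum. So there are $R_0,c>0$ such that for any such $x$ and $\xi$,
\begin{equation}\label{eq_good}
|df_i(\xi)|\geq c\qquad\text{for some $i$ with }\dist(x,x_i)\leq R_0.
\end{equation}
We put $R_1:=2R_0+2$, and assume that $R\geq R_1+1$.

Let $Z$ be a maximal $\frac15$-separated subset of $\B$. The sets $\phi_z(\{|u|\leq\frac14\})$, $z\in Z$, cover $\B$. The \emph{stage} of $z\in Z$ is the integer $j:=\lfloor(t(z)-R_1)_+/2R\rfloor$. We put
\[
J_z:=\{i:\ t_i<2jR\ \text{ or }\ \Lambda_i(z)\leq e^R\},\qquad
\Phi_z:=a(t(z))^{-1}\sum_{i\in J_z}a_if_i^zv_i.
\]
By (\ref{eq_Lambda}), the inequality $\Lambda_i(z)\leq e^R$ implies $t_i\leq t(z)+R+1$. So $J_z$ is contained in the layers up to $j+1$. By (\ref{eq_B2}) and Cauchy's estimates, for any choice of the vectors, the first and second derivatives of $\Phi_z$ and of $a(t(z))^{-1}F^z$ are bounded by $C$ on $\{|u|\leq\frac14\}$. On the same set,
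\begin{equation}\label{eq_tail}
\big\|d\big(a(t(z))^{-1}F^z-\Phi_z\big)\big\|\leq\eta,\qquad\text{where }\eta:=Ce^{-(M-n-2)R}=Ce^{-(12n+1)R}.
\end{equation}
Let $B_z$ be the event that $|d\Phi_z(u)\xi|\leq2\eta$ for some $|u|\leq\frac14$ and some unit vector $\xi\in\C^n$.

We fix the layers before $j$ arbitrarily, and bound the probability of $B_z$ for $z$ of stage $j$. For given $u$ and $\xi$, (\ref{eq_good}) provides an index $i$ with $|df_i^z(u)\xi|\geq c$ and $\dist(z,x_i)\leq R_0+1$. It satisfies $|t_i-t(z)|\leq R_1$ and $\Lambda_i(z)\leq e^{R_1}$. So it lies in $J_z$ and in one of the layers $j,j+1$, and $a_i\geq a(t(z))/C$. Since $V_i$ has real dimension $4n$, conditioning on the other vectors gives
\[
\mathbb{P}\big(|d\Phi_z(u)\xi|\leq3\eta\big)\leq C\eta^{4n}.
\]
The function $|d\Phi_z(u)\xi|$ is $C$-Lipschitz on $\{|u|\leq\frac14\}\times\mathbb{CP}^{n-1}$, which has real dimension $4n-2$. A union bound over a net of $C\eta^{2-4n}$ points gives
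\begin{equation}\label{eq_prob}
\mathbb{P}(B_z)\leq p^2,\qquad\text{where }p:=Ce^{-(12n+1)R}.
\end{equation}

\emph{Step 3: avoiding the bad events.}
We fix the layers one after another, keeping the following property. After the layers before $j$ are fixed, no event of stage at most $j-2$ occurs, and each event of stage $j-1$ has probability at most $p$ over the choice of layer $j$. For $j=0$, there is nothing to check.

To fix layer $j$, we have to avoid finitely many events of two kinds:
\begin{itemize}
\item for $z$ of stage $j-1$, the event $B_z$;
\item for $z$ of stage $j$, the event that the conditional probability of $B_z$, given layer $j$, exceeds $p$.
\end{itemize}
Each has probability at most $p$, by the induction hypothesis in the first case, and by (\ref{eq_prob}) and Markov's inequality in the second. The event attached to $z$ depends only on the vectors $v_i$ of layer $j$ with $\Lambda_i(z)\leq e^R$. For these indices, $t(z)-t_i\leq2R+R_1$, so $\dist(z,x_i)\leq3R+1$ by (\ref{eq_Lambda}). Thus two events sharing a variable are attached to points at distance at most $6R+2$. A hyperbolic ball of radius $s$ has volume at most $Ce^{2ns}$, so each event shares variables with at most $Ce^{12nR}$ others. We now fix $R$ so large that the local lemma applies. This completes the induction.

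For the resulting map, no event $B_z$ occurs. By (\ref{eq_tail}), we obtain
\[
|dF^z(u)\xi|\geq\eta\,a(t(z))\,|\xi|,\qquad z\in Z,\quad|u|\leq\tfrac14.
\]
This is the lower bound on $g$. Since the second derivatives of $F^z$ are at most $Ca(t(z))$ there, the second fundamental form of $F$ is bounded by $C/a(t)$. The Gauss equation gives the bound on $K$.

\emph{Step 4: boundedness.}
For $i$ in layer $j$, the vector $v_i$ is orthogonal to $S_{j-1}(x_i)$. Hence, by (\ref{eq_adm}), (\ref{eq_A1}) and (\ref{eq_A2}),
\[
|\scal{F_i(x_i)}{v_i}|\leq\sum_{t_i-4R\leq t_l\leq t_i}a_l|f_l(x_i)|\leq Ca_i.
\]
By (\ref{eq_B1}), we get $|\scal{F_i(z)}{v_i}|\leq Ca_i\Lambda_i(z)^{1/2}$ for all $z\in\B$. As in (\ref{eq_T}), it follows that
\[
|F_{i+1}(z)|^2-|F_i(z)|^2\leq Ca_i^2\Lambda_i(z)^{-n-1}.
\]
By (\ref{eq_A2}), we conclude that $|F|^2\leq C\sum_{s=0}^\infty a(s)^2<\infty$.
\end{proof}

\section{Curvature and volume growth}\label{sect_geom}

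In this section, we deduce from Theorem \ref{thm_precise} and Proposition \ref{prop_low} the other results stated in the introduction.

\subsection{Curvature of the embeddings, a proof of Theorem \ref{thm_hyp}}\label{sect_curv}

Let $F$ be as in Theorem \ref{thm_precise}, and fix $z\in\B$. The function $|F^z(u)|^2$ is a potential of $\phi_z^*g$, and $D(u,u)$ is a potential of $\phi_z^*g_0=g_0$. The expression in (\ref{eq_local}) is holomorphic in $(u,\overline w)$. By Cauchy's estimates, for any $j\geq 0$, there is $C_j>0$, depending only on $n$ and $j$, such that
\begin{equation}\label{eq_cauchy}
\big|\nabla^j\big(a_*^{-2}g-g_0\big)\big|(z)\leq C_j\epsilon,\qquad\text{where }a_*\text{ is the constant }a(t(z)).
\end{equation}
In particular, when $\epsilon$ is small, we have for some $C>0$ depending only on $n$,
\begin{equation}\label{eq_pinch}
\tfrac14a(t)^2g_0\leq g\leq4a(t)^2g_0,\qquad
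-\frac{4+C\epsilon}{a(t)^2}\leq K\leq-\frac{1-C\epsilon}{a(t)^2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm_hyp}]
We apply Theorem \ref{thm_precise} with $a=1$ and a sufficiently small $\epsilon$. The estimates follow from (\ref{eq_cauchy}) and (\ref{eq_pinch}). By (\ref{eq_norm}), we have $|F|^2\geq t-C$, so $F$ is proper.
\end{proof}

\subsection{The critical growth, proofs of Theorem \ref{thm_main} and its corollaries}

We first explain how to choose the function $a$. On $\B$, we take the origin as the base point.

\begin{lem}\label{lem_a}
Assume that $1/G$ is integrable, and let $\theta,\lambda>0$. There is a $\theta$-admissible function $a$ with $\int_0^\infty a^2<\infty$, such that any Riemannian metric $g\geq4\lambda^{-2}a(t)^2g_0$ on $\B$ is complete and satisfies
\begin{equation}\label{eq_aG}
\lambda/a(t)\leq G(r).
\end{equation}
\end{lem}

\begin{proof}
For $s\in\R$, we put
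\[
\nu(s):=\frac{\lambda}{G(s_+/\lambda)},\qquad\mu(s):=\sup_{h\geq0}\big(\nu(s-h)-\theta h\big).
\]
The function $\mu$ is nonincreasing and $\theta$-Lipschitz, and $\mu\geq\nu>0$. For $s\geq0$, by separating the cases $h\leq s/2$ and $h\geq s/2$, we get
\[
\mu(s)\leq\nu(s/2)+(\nu(0)-\theta s/2)_+.
\]
So $\mu$ is integrable on $[0,\infty)$. Let $\psi$ solve $\psi'=\mu(\psi)$, $\psi(0)=0$. It is a diffeomorphism of $[0,\infty)$. We put $a:=\psi'=\mu\circ\psi$. Then $(\log a)'=\mu'\circ\psi\in[-\theta,0]$ almost everywhere, so $a$ is $\theta$-admissible. Moreover, $\int_0^\infty a^2=\int_0^\infty\mu<\infty$.

Since $t\leq2\dist(0,\cdot)$ and $a$ is nonincreasing, we have
\begin{equation}\label{eq_r}
r(z)\geq\frac2\lambda\int_0^{\dist(0,z)}a(2s)\,ds\geq\frac{\psi(t(z))}{\lambda}.
\end{equation}
Hence $r$ is an exhaustion function, and $g$ is complete. Finally,
\[
a(t)\geq\nu(\psi(t))=\frac{\lambda}{G(\psi(t)/\lambda)}\geq\frac{\lambda}{G(r)}.\qedhere
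\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
(i)$\Rightarrow$(iv). We apply Theorem \ref{thm_precise} with a parameter so small that the constants in the curvature bounds (\ref{eq_pinch}) lie in $[\frac12,5]$ and have ratio at most $4+\epsilon$. This fixes $N$ and $\theta$. We take $a$ from Lemma \ref{lem_a} with $\lambda=4$. By (\ref{eq_pinch}) and (\ref{eq_aG}), the metric is complete, and
\[
-G(r)^2\leq K\leq-\tfrac12a(0)^{-2}.
\]
As $a$ is nonincreasing and square integrable, it tends to $0$. So by (\ref{eq_norm}), $|F(z)|^2$ tends to $\int_0^\infty a^2$ as $|z|\to1$. By the maximum principle, $F$ takes values in the open ball of radius $(\int_0^\infty a^2)^{1/2}$, and it is proper as a map to this ball. Being an injective immersion, it is an embedding.

(i)$\Rightarrow$(iii). We apply Proposition \ref{prop_low} to the function $a$ from Lemma \ref{lem_a}, with $\theta=\frac18$ and $\lambda^2\geq\max\{4/c,C\}$.

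(ii)$\Rightarrow$(i). Assume that $1/G$ is not integrable. By convolution, we find a smooth nondecreasing function $\widetilde G$ with $1+G(s)\leq\widetilde G(s)\leq1+G(s+1)$. Let $\chi$ be a smooth nondecreasing function, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. The function $h(s):=\int_0^s\chi/\widetilde G$ tends to infinity, and $h''\leq C$. For $r\geq1$, the Laplacian comparison theorem gives $\Delta r\leq C\widetilde G(r)$ in the sense of upper barriers. Hence $\Delta\,h(r)\leq C$ everywhere in the same sense. Since the immersion is complete and bounded, the function $|F|^2-\eta\,h(r)$ attains its maximum for any $\eta>0$. As $\Delta|F|^2=4n$, at a maximum point we get $4n\leq C\eta$, which is false for small $\eta$.

Finally, (i) is unchanged when $G$ is multiplied by a positive constant, and $|K|\leq G(r)^2$ implies $\mathrm{Ric}\geq-(2n-1)G(r)^2$. So each of (iii) and (iv) implies (i), and (i) implies (ii).
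\end{proof}

\begin{rem}\label{rem_power}
Let $\beta>1$. In the proof of Lemma \ref{lem_a}, we may take directly $\mu(s):=\theta\beta^{-1}(1+s)^{-\beta}$. Since $t\geq2\dist(0,\cdot)-2$, the bounds (\ref{eq_pinch}) and (\ref{eq_r}) give $\psi(t)/4\leq r\leq\psi(t)+2a(0)$. The embedding in (iv) then satisfies
\[
-C(1+r)^{2\beta}\leq K\leq-C^{-1}(1+r)^{2\beta}.
\]
\end{rem}

\begin{proof}[Proof of Corollary \ref{cor_vol}]
Assume that the integral diverges. By Grigor'yan's criterion \cite[Theorem 9.1]{Gri}, a complete manifold with the stated volume bound is stochastically complete. By Pigola--Rigoli--Setti \cite{PRS}, any $\mathcal{C}^2$ function $f$ which is bounded above on such a manifold satisfies $\inf\Delta f\leq0$. This excludes a bounded immersion, since $\Delta|F|^2=4n$.

If the integral converges, we define $G$ by
\[
\frac1{G(s)}:=8n\int_{s/2}^\infty\frac{ds'}{v(s')}.
\]
Then $1/G$ is integrable, and $sG(s)\leq v(s)/4n$. For the immersion from Theorem \ref{thm_main}, Bishop's inequality gives
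\[
\mathrm{Vol}\{r\leq s\}\leq Cs^{2n}e^{(2n-1)sG(s)}\leq Cs^{2n}e^{v(s)/2}.
\]
The convergence of the integral implies that $v(s)/s^2\to\infty$, and the result follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_top}]
After an automorphism of $\B$, we may assume that $0\in Y$. For holomorphic vector fields $\xi,\xi'$, the connection of $g_0$ differs from the Euclidean one by
\[
\delta^{-1}\big(\scal{\xi}{z}\xi'+\scal{\xi'}{z}\xi\big).
\]
This is tangent to $Y$ when $\xi$ and $\xi'$ are. So the second fundamental forms of $Y$ for the two metrics agree modulo $TY$. The Euclidean one is bounded, since $W$ is smooth near $\overline\B$. As $|\xi|\leq\delta^{1/2}|\xi|_{g_0}$ and $|\xi|_{g_0}\leq\delta^{-1}|\xi|$, the one for $g_0$ is bounded in the norm of $g_0$.

Now let $F$ be as in Theorem \ref{thm_precise}, with a fixed small $\epsilon$. By (\ref{eq_cauchy}) and the Gauss equation, the sectional curvatures of $(Y,g|_Y)$ are bounded in absolute value by $C_Y\,a(t)^{-2}$, where $C_Y$ does not depend on $a$. We take $a$ from Lemma \ref{lem_a}, with $\lambda^2\geq\max\{16,C_Y\}$. As in the proof of Theorem \ref{thm_main}, $F$ is a complete proper embedding in a ball, and so is $F|_Y$. The distance in $Y$ is at least the distance in $(\B,g)$, so (\ref{eq_aG}) gives $|K|\leq G(r)^2$ on $Y$. Finally, by (\ref{eq_cauchy}), the holomorphic bisectional curvature of $g$ is bounded above by a negative constant, and this curvature does not increase on passing to a complex submanifold.
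\end{proof}

\end{document}
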